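\documentclass[10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{geometry,amsmath,amssymb,amsthm,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\renewcommand{\thetheorem}{\Alph{theorem}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\db}{\bar\partial}

\title{Metric rigidity of finite energy spaces on compact K\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Given a compact K\"ahler manifold $X$ and a model type envelope $\psi$ of non-zero mass in a big class $\{\theta\}$, we prove that the abstract metric space $\big(\cE^1(X,\theta,\psi),d\big)$ determines $X$ up to bimeromorphic equivalence and complex conjugation. Every isometry between two such spaces is induced by a bimeromorphic or anti-bimeromorphic map.\\
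For K\"ahler classes we also determine the isometries of $\big(\cE^p(X,\omega),d_p\big)$ for every $p\in[1,\infty)$. They come from biholomorphisms, anti-biholomorphisms and additive constants, together with one known involution when $p=2$. No regularity is assumed on the isometries.\\
As a consequence, the finite energy space of the canonical class is a complete birational invariant, up to conjugation, of manifolds of general type.
\end{abstract}

\section{Introduction}
Let $(X,\omega)$ be a compact connected K\"ahler manifold of dimension $n\geq1$. The search for canonical metrics in the class $\{\omega\}$ is largely carried out through the geometry of the space of K\"ahler potentials
$$
\cH:=\{u\in C^\infty(X)\,:\,\omega_u:=\omega+dd^cu>0\}.
$$
For $p\in[1,\infty)$, the $L^p$ norms with respect to the probability measures $\omega_u^n/\int_X\omega^n$ define a distance $d_p$ on $\cH$. The case $p=2$ is the Riemannian structure of \cite{Mab87}, \cite{Sem92}, \cite{Don99} and \cite{Che00}. The general case is due to Darvas, who identified the completion of $(\cH,d_p)$ with the finite energy class $\cE^p(X,\omega)$ (\cite{Dar15}, \cite{Dar17}).

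For $p=1$ the construction extends to much more singular potentials. Let $\theta$ be a smooth closed real $(1,1)$-form and let $\psi\in PSH(X,\theta)$ be a \emph{model type envelope} of mass $V_\psi:=\int_X\theta_\psi^n>0$ (see section \ref{sec:pre}). Darvas, Di Nezza and Lu \cite{DDL18} attached to $\psi$ an energy $E$ and a finite energy class $\cE^1(X,\theta,\psi)$, on which one solves Monge-Amp\`ere and K\"ahler-Einstein equations with prescribed singularities. Trusiani \cite{Tru22} and Xia \cite{Xia19} proved that
$$
d(u,v):=E(u)+E(v)-2E\big(P(u,v)\big)
$$
is a complete distance on this class, where $P(u,v)$ is the largest $\theta$-psh function below $u$ and $v$. It equals $d_1$ when $\theta=\omega$ and $\psi=0$.\\

These spaces are used as metric spaces in their own right. In the existence/properness principle of \cite{DR17}, properness is measured modulo a group acting by $d_1$-isometries. In \cite{Tru22}, spaces with different $\psi$ are compared in a Gromov-Hausdorff sense. This raises the question of which of them are isometric, and through which maps. For Teichm\"uller space the isometries were determined by Royden \cite{Roy71}, starting from the shape of the infinitesimal norm. Here that norm carries no information, since every tangent space of $\cH$ has completion $L^p([0,1])$. Our first result shows that the distance nevertheless remembers the manifold.

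By an \emph{isometry} we mean a distance preserving bijection. We write $\langle T\rangle$ for the non-pluripolar part of a closed positive $(1,1)$-current $T$. Its pull-back by a bimeromorphic map is computed where the map is an isomorphism and is extended by zero. A map is \emph{anti-bimeromorphic} if it is bimeromorphic onto the conjugate manifold.

\begin{theorem}\label{thmA}
Let $X,Y$ be compact connected K\"ahler manifolds, let $\psi\in PSH(X,\theta)$ and $\phi\in PSH(Y,\eta)$ be model type envelopes of non-zero mass, and let
$$
F:\big(\cE^1(X,\theta,\psi),d\big)\to\big(\cE^1(Y,\eta,\phi),d\big)
$$
be an isometry. Then $\dim X=\dim Y$, $V_\psi=V_\phi$, and there is a bimeromorphic or anti-bimeromorphic map $f:Y\dashrightarrow X$ such that
$$
F(u)-F(v)=(u-v)\circ f,\qquad \langle\eta+dd^cF(u)\rangle=\pm f^*\langle\theta+dd^cu\rangle
$$
for all $u,v$, with the minus sign in the anti-bimeromorphic case.

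Conversely, suppose that $f$ is bimeromorphic or anti-bimeromorphic and that $\langle\eta_{v_0}\rangle=\pm f^*\langle\theta_{u_0}\rangle$ for one pair of points $u_0,v_0$ of the two spaces. Then $u\mapsto v_0+(u-u_0)\circ f$ is an isometry.
\end{theorem}

For K\"ahler classes the map $f$ has no indeterminacy, and we can treat every exponent. When $p=2$ there is one more isometry, the \emph{Monge-Amp\`ere flip} $I(u):=u-2E(u)$ (see \cite{Dar21}).

\begin{theorem}\label{thmB}
Let $(X,\omega)$, $(Y,\eta)$ be compact connected K\"ahler manifolds, let $p\in[1,\infty)$, and let $F:\big(\cE^p(X,\omega),d_p\big)\to\big(\cE^p(Y,\eta),d_p\big)$ be an isometry. If $p\neq2$, then
\begin{equation}\label{eq:geom}
F(u)=u\circ f+h,\qquad \eta+dd^ch=\pm f^*\omega,
\end{equation}
where $f:Y\to X$ is biholomorphic or anti-biholomorphic and $h\in C^\infty(Y)$. If $p=2$, then $F$ or $F\circ I$ has this form.
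\end{theorem}

Thus for $p\neq2$ the isometry group of $\cE^p(X,\omega)$ is the product of $\R$ with the group of holomorphic automorphisms preserving $\{\omega\}$ and anti-holomorphic ones reversing it. In particular the group in the principle of \cite{DR17} necessarily acts through automorphisms and constants. Passing to completions, Theorem \ref{thmB} also describes the isometries of $(\cH,d_p)$.

\begin{corollary}\label{corC}
\begin{itemize}
\item[i)] Two projective manifolds of general type $X,Y$ have isometric spaces $\cE^1\big(X,c_1(K_X)\big)$ and $\cE^1\big(Y,c_1(K_Y)\big)$ if and only if $Y$ is birational to $X$ or to its conjugate.
\item[ii)] If $\psi_1\leq\psi_2$ are distinct model type envelopes of non-zero mass, then $\cE^1(X,\theta,\psi_1)$ and $\cE^1(X,\theta,\psi_2)$ are not isometric.
\end{itemize}
\end{corollary}

In $(i)$ the envelope is the one with minimal singularities. Part $(ii)$ says that the spaces glued together in \cite{Tru22} are pairwise different as metric spaces.\\

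Geodesics for $d$ are far from unique, so it is not clear at the outset that an isometry respects any pluripotential construction. The proof of Theorem \ref{thmA} starts from the observation that the pointwise inequality $\min(u_1,\dots,u_m)\leq v$ can be read from the ordered set $\cE^1(X,\theta,\psi)$, although the minimum is not an element of it. We use this to characterize the translations $u\mapsto u+c$ as the isometries with bounded displacement, and then to prove that every isometry is affine. An affine isometry is induced by a measurable map. This map turns out to be weakly harmonic, and then meromorphic. Theorem \ref{thmB} is reduced to Theorem \ref{thmA}. For $p=2$ the reduction rests on a description of flat triangles in terms of the envelope $P(\cdot,\cdot)$.

\subsection{Related Works}
The closest results are due to Lempert \cite{Lem19}, who described the differentials of smooth local isometries of Mabuchi's metric, and to Darvas \cite{Dar21}. Using Lempert's theorem, Darvas proved the conclusion of Theorem \ref{thmB} for $p=2$ and for \emph{differentiable} Riemannian isometries of $\cH$. He also showed that $\cE^2$ has no local symmetries. To my knowledge the classification was open for the completion $\cE^2$, for every $p\neq2$, and in all singular settings. Our proofs do not use these two papers.

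Recovering a space from a lattice of functions is an idea of Kaplansky \cite{Kap47}; for convex functions see Artstein-Avidan and Milman \cite{AM09}. The measures $\nu_{u,v}$ of section \ref{sec:B} are those of Berndtsson \cite{Ber18}, and flats obtained by reparametrizing the velocity of a geodesic were studied by Reboulet and Witt Nystr\"om \cite{RWN23}. Corollary \ref{corC}$(i)$ is a non-linear counterpart of the birational Torelli theorem for pluricanonical pseudonorms of Chi and Yau \cite{CY08}.

\subsection{Structure of the paper}
Section \ref{sec:pre} collects the preliminaries. In section \ref{sec:aff} we prove that isometries are affine. Section \ref{sec:A} completes the proofs of Theorem \ref{thmA} and Corollary \ref{corC}, and section \ref{sec:B} contains the proof of Theorem \ref{thmB}.

\section{Preliminaries}\label{sec:pre}
We write $\theta_u:=\theta+dd^cu$, and all products of currents are non-pluripolar products (\cite{BEGZ10}). For a function $h$ we set $P(h):=(\sup\{u\in PSH(X,\theta):u\leq h\})^*$ and $P(u_1,\dots,u_m):=P(\min_iu_i)$. A $\theta$-psh function $\psi$ is a model type envelope if $\psi=(\lim_{C\to\infty}P(\psi+C,0))^*$. We fix one with $V_\psi>0$ and put
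$$
\cP:=\{u\in PSH(X,\theta)\,:\,u\leq\psi+C\text{ for some }C\},\qquad MA(u):=\theta_u^n/V_\psi .
$$
Every $u\in\cP$ satisfies $u\leq\psi+\sup_Xu$.

\subsection{The space $\cE^1(X,\theta,\psi)$.}
If $u-\psi$ is bounded we set
$$
E(u):=\frac1{(n+1)V_\psi}\sum_{j=0}^n\int_X(u-\psi)\,\theta_u^j\wedge\theta_\psi^{n-j},
$$
and in general $E(u):=\lim_jE(\max(u,\psi-j))$. Thus $E(u+c)=E(u)+c$; see Remark \ref{rem:norm} for this normalization. We abbreviate $\cE:=\cE^1(X,\theta,\psi)=\{u\in\cP:E(u)>-\infty\}$.

\begin{prop}\label{prop:known}
The following hold.
\begin{itemize}
\item[i)] $\cE$ is convex, stable under $P(\cdot,\cdot)$, and contains every element of $\cP$ lying above one of its elements. The space $(\cE,d)$ is complete, and $d$-convergence implies $L^1$-convergence. A monotone sequence converging a.e.\ to an element of $\cE$ converges for $d$.
\item[ii)] $E(v)-E(u)=\frac1{(n+1)V_\psi}\sum_j\int_X(v-u)\,\theta_u^j\wedge\theta_v^{n-j}$ for $u,v\in\cE$.
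\item[iii)] $d\big(P(u,w),P(v,w)\big)\leq d(u,v)$ for $u,v,w\in\cE$.
\item[iv)] There is $C$ such that $\int_X|u-v|MA(u)\leq Cd(u,v)$ and $u\leq\psi+Cd(u,\psi)+C$ for all $u,v\in\cE$.
\item[v)] If $h$ is quasi-continuous and $P(h)\in PSH(X,\theta)$, then $MA(P(h))$ is carried by $\{P(h)=h\}$.
\item[vi)] There are $\rho\in\cP$ and a K\"ahler form $\omega$ with $\rho\leq\psi$ and $\theta_\rho\geq\omega$.
\end{itemize}
\end{prop}
For $(i)$--$(iv)$ see \cite[\S\S2--3]{Tru22}, and \cite{Xia19}, \cite{DDL23} for big classes. Point $(v)$ is in \cite[\S2]{DDL23} and point $(vi)$ in \cite[\S3]{DX24}.

We fix $\rho$ and $\omega$ as in $(vi)$, so that $\rho+\chi\in\cP$ for every $\omega$-psh function $\chi$. Note that $\cE$ is a lattice, with supremum $\max(u,v)$ and infimum $P(u,v)$.

\begin{lem}\label{lem:bus}
Let $u,v\in\cE$. Then $u\leq v$ if and only if $d(u,v)=E(v)-E(u)$. If $w_s\in\cE$ and $w_s\leq\psi-s+C$, then $d(u,w_s)+E(w_s)\to E(u)$ as $s\to+\infty$. In particular
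\begin{equation}\label{eq:bus}
E(u)-E(v)=\lim_{s\to+\infty}\big(d(u,v-s)-s\big).
\end{equation}
\end{lem}
\begin{proof}
The first claim follows from $d(u,v)-E(v)+E(u)=2d(u,P(u,v))$. The second is clear when $u-\psi$ is bounded, since then $w_s\leq u$ for large $s$. Such $u$ are dense, and both sides are $1$-Lipschitz in $u$.
\end{proof}

\subsection{Quasi-psh functions and their differences.}
The plurifine topology is the coarsest one making all local psh functions continuous. Its non-empty open sets have positive Lebesgue measure. On such a set $\langle\theta_u\rangle$ depends only on the restriction of $u$, and a non-pluripolar product depends only on the restrictions of the non-pluripolar parts of its factors (\cite{BT87}, \cite{BEGZ10}).

For each $x\in X$ we fix an $\omega$-psh function $\ell_x\leq0$ which is smooth away from $x$ and equals $\kappa\log|z|+\mathrm{const}$, $\kappa>0$, in coordinates centered at $x$. The next lemma will be applied to large multiples of a given function.

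\begin{lem}\label{lem:peak}
Let $\chi$ be a bounded quasi-psh function and $x\in X$. There is a bounded $\omega$-psh function $g\geq\chi$ with $g\leq\chi+1$ near $x$. If $\chi$ is psh near $x$, one can take $g=\chi$ near $x$.
\end{lem}
\begin{proof}
Choose a small coordinate ball $B$ centered at $x$ and $A\geq0$ such that $\chi+A|z|^2$ is psh on $B$, with $A=0$ in the second case. For $K$ large, take $g:=\max(\chi+A|z|^2,\ell_x+K)$ on $B$ and $g:=\ell_x+K$ elsewhere.
\end{proof}

Let $\cD(X)$ be the vector space of differences of quasi-psh functions, modulo equality a.e. Its elements are defined pointwise outside a pluripolar set.

\begin{lem}\label{lem:dsh}
Let $h,h'\in\cD(X)$ be bounded. Then $h\in W^{1,2}$ and $dd^ch$ does not charge pluripolar sets. If $h=h'$ on a plurifine open set, then $dd^ch=dd^ch'$ there. Moreover
\begin{equation}\label{eq:prod}
\partial\db(hh')=h\,\partial\db h'+h'\,\partial\db h+\partial h\wedge\db h'+\partial h'\wedge\db h .
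\end{equation}
\end{lem}
\begin{proof}
Work in a chart and let $h_\eps$ be the convolution of $h$ with a radial mollifier. Since $h$ is bounded and $\Delta h$ is a measure, the identity $2|\nabla h_\eps|^2=\Delta(h_\eps^2)-2h_\eps\Delta h_\eps$ bounds $\nabla h_\eps$ in $L^2_{loc}$. So $h\in W^{1,2}$, and the coefficients of $dd^ch$ are measures lying in $W^{-1,2}_{loc}$. Such measures vanish on sets of zero Newtonian capacity, hence on pluripolar sets. Locality now follows from that of non-pluripolar parts.

Finally let $\eps\to0$ in \eqref{eq:prod} for $h_\eps,h'_\eps$. The gradients converge in $L^2_{loc}$. For a test function $\varphi$, the mollification of $\varphi h_\eps$ converges boundedly to $\varphi h$ outside a pluripolar set. Hence $h_\eps\partial\db h'_\eps\to h\,\partial\db h'$, and likewise for the other term.
\end{proof}

\section{From the distance to the affine structure.}\label{sec:aff}
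\subsection{The order detects pointwise minima.}
\begin{lem}\label{lem:min}
Let $u_1,\dots,u_m,v\in\cE$. Then $\min_iu_i\leq v$ on $X$ if and only if
$$
P\big(\max(u_1,w),\dots,\max(u_m,w)\big)=w\quad\text{for all }w\in\cE\text{ with }w\geq v.
$$
In particular, order isomorphisms between two spaces $\cE$ preserve the relation $\min_iu_i\leq v$.
\end{lem}
\begin{proof}
The left-hand side is $P(h)$ with $h=\max(\min_iu_i,w)$, and $h=w$ if $\min_iu_i\leq v\leq w$.

Conversely, suppose that $\{v<\min_iu_i\}\neq\emptyset$. This set has positive measure, so $O:=\{v<\rho+c<\min_iu_i\}$ is non-empty for some $c\in\R$. Put $w:=\max(v,\rho+c)\in\cE$. On the plurifine open set $O$ we have $MA(w)=MA(\rho)\geq\omega^n/V_\psi$ and $w<h$. By Proposition \ref{prop:known}$(v)$, $w\neq P(h)$.
\end{proof}

\begin{defn}
A \emph{cell} is a tuple $R=(v;u_1,\dots,u_m)$ of elements of $\cE$ whose \emph{base} $O_R:=\{v<\min_iu_i\}$ is non-empty. We call $v$ its \emph{floor}. A \emph{refinement} of $R$ is a cell obtained by increasing $v$ and appending more functions $u_i$.
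\end{defn}

Refining shrinks the base. By Lemma \ref{lem:min}, an order automorphism $G$ of $\cE$ maps cells to cells and refinements to refinements. We may thus refine the pair $(R,GR)$ by refining either of its members.

\begin{lem}\label{lem:ref}
Let $R$ be a cell, let $\chi_1,\dots,\chi_k$ be quasi-psh, and let $x_0\in O_R$ be a point where $\rho$ and all $\chi_j$ are finite. For every $\delta>0$ there is a refinement on whose base $|\chi_j-\chi_j(x_0)|<\delta$ for all $j$. In particular the base can be placed in any ball around $x_0$.
\end{lem}
\begin{proof}
Consider the region $\{(x,t):v(x)<t<\min_iu_i(x)\}\subset X\times\R$, which projects onto $O_R$, and a point $(x_0,t_0)$ in it. Given $w\in\cP$ finite at $x_0$ and $\delta'>0$, put
$$
w_\pm:=\max\big(v,\,w-w(x_0)+t_0\pm\delta'\big)\in\cE .
$$
Replace $v$ by $w_-$ and append $w_+$. The new region contains $(x_0,t_0)$, and $|t-t_0-w(x)+w(x_0)|<\delta'$ on it. Do this successively for $w=\rho$ and $w=\rho+\eps\chi_j$, where $\eps>0$ makes each $\eps\chi_j$ $\omega$-psh. Subtracting, $\eps|\chi_j-\chi_j(x_0)|<2\delta'$ on the final base. The last claim holds because smooth functions are quasi-psh.
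\end{proof}

\begin{lem}\label{lem:ext}
For a cell $R$ with floor $v$, the set $\{w\in\cE:w\leq v\text{ on }O_R\}$ has a largest element $V_R$. We have $V_R=v$ on $O_R$, and $GV_R=V_{GR}$ for every order automorphism $G$. If $w\in\cE$ and $w\geq V_R+M$ on $O_R$, then $M\leq Cd(w,V_R)$ with $C$ independent of $R$.
\end{lem}
\begin{proof}
As $O_R$ has positive measure, the competitors are uniformly bounded above. Their regularized supremum lies between $v$ and $\psi+C$, so it belongs to $\cE$. It is $\leq v$ a.e.\ on the plurifine open set $O_R$, hence everywhere on it. The competitors are the $w$ with $\min(w,u_1,\dots,u_m)\leq v$, so $GV_R=V_{GR}$ by Lemma \ref{lem:min}.

For the last claim let $h:=V_R+\min\big((V_R+M-w)_+,1\big)$. Then $V_R\leq h\leq V_R+1$ and $h=v$ on $O_R$. So $P(h)$ is a competitor, and $P(h)=V_R$. By Proposition \ref{prop:known}$(v)$, the probability measure $MA(V_R)$ is carried by $\{w\geq V_R+M\}$. We conclude by Proposition \ref{prop:known}$(iv)$.
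\end{proof}

\subsection{Isometries with bounded displacement.}
\begin{prop}\label{prop:bdd}
Let $G$ be an isometry of $\cE$ with $\sup_ud(Gu,u)<\infty$. Then $Gu=u+c$ for a constant $c$.
\end{prop}
\begin{proof}
\textbf{Step 1: $G$ preserves the order.} Proposition \ref{prop:known}$(iv)$ gives $G^{\pm1}(\psi+s)\leq\psi+s+C$ for all $s\in\R$. Apply Lemma \ref{lem:bus} to both sides of
$$
d\big(Gu,G(\psi-s)\big)-d\big(Gv,G(\psi-s)\big)=d(u,\psi-s)-d(v,\psi-s).
$$
We get $E(Gu)-E(Gv)=E(u)-E(v)$, so $G$ is an order automorphism by the same lemma. The bound for $G^{-1}$ then gives
\begin{equation}\label{eq:two}
\psi+s-C\leq G(\psi+s)\leq\psi+s+C\qquad(s\in\R).
\end{equation}

\textbf{Step 2: $O_R$ and $O_{GR}$ cannot be separated.} We claim that for every cell $R$ and every quasi-psh function $\chi$,
\begin{equation}\label{eq:sep}
\inf_{O_R}\chi\leq\sup_{O_{GR}}\chi,\qquad\inf_{O_{GR}}\chi\leq\sup_{O_R}\chi .
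\end{equation}
By symmetry it suffices to prove the first inequality. If it fails, it fails for all refinements. Using Lemma \ref{lem:ref} twice, we arrange that $\rho$ and the respective floors are bounded on $O_R$ and $O_{GR}$. Under refinement a floor increases, but on the base it stays below $u_1$ (resp.\ $Gu_1$). So one constant $C_0$ bounds the absolute values of these functions on the bases of all further refinements.

Fix $M>0$. Truncating and rescaling $\chi$, we find a bounded quasi-psh function $\chi_M$ which is $\geq M$ on $O_R$ and vanishes on $O_{GR}$. Pick $x\in O_{GR}$. Lemma \ref{lem:peak} gives an $\omega$-psh function $g\geq\chi_M$ with $g\leq\chi_M+1$ on a ball $B\ni x$. Refine so that $O_{GR}\subset B$. Then $\rho+g-2C_0-1$ lies below the floor of $GR$ on $O_{GR}$. Its maximum with $V_{GR}$ is a competitor, so it lies below $V_{GR}$ on $X$. Hence
$$
GV_R=V_{GR}\geq V_R+M-4C_0-1\quad\text{on }O_R .
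$$
By Lemma \ref{lem:ext}, $M-4C_0-1\leq Cd(GV_R,V_R)$. This is absurd for $M$ large.

\textbf{Step 3: $G$ acts pointwise.} We claim that for $u,v\in\cE$ and $x\in X$,
\begin{equation}\label{eq:loc}
u(x)>v(x)\ \Longrightarrow\ Gu(x)\geq Gv(x).
\end{equation}
Otherwise the plurifine open set $\{u>v\}\cap\{Gu<Gv\}$ contains a point $x_0$ where $\rho$ and $Gu$ are finite. Put $4\delta:=Gv(x_0)-Gu(x_0)>0$. Refine $R=(v;u)$ so that on $O_R$ the functions $Gu,Gv$ are within $\delta$ of their values at $x_0$. Refine again so that on $O_{GR}$ they are within $\delta$ of their values at a point $x_1\in\{Gu>Gv\}$. By \eqref{eq:sep}, $Gv(x_0)\leq Gv(x_1)+2\delta$ and $Gu(x_1)\leq Gu(x_0)+2\delta$. Thus $Gv(x_0)-Gu(x_0)<4\delta$, a contradiction.

\textbf{Step 4: blow-up.} Fix $x$ with $\rho(x)>-\infty$ and set $\gamma(s):=G(\psi+s)(x)$, a non-decreasing function. We show that $\gamma$ is convex. In coordinates centered at $x$, a quasi-psh function $w$ which is finite at $x$ satisfies $w(rz)\to w(x)$ in $L^1_{loc}(\mathbb C^n)$ as $r\to0$, by upper semicontinuity and the mean value inequality. Choose a sequence $r\to0$ along which this convergence holds a.e.\ for $\rho$, $\psi$ and all $G(\psi+s)$, $s\in\mathbb Q$. For fixed $j$ let
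$$
u_r:=\max(\rho+\ell_x-\kappa\log r,\ \psi-j)\in\cE .
$$
Then $(u_r-\psi)(rz)\to\max(\kappa\log|z|+c,-j)$ a.e., with $c$ independent of $j$. These functions are locally uniformly bounded above, because $\rho\leq\psi$.

Now compare $u_r$ with the functions $\psi+s$ by means of \eqref{eq:loc}. It follows that the functions $(Gu_r)(rz)$ are locally uniformly bounded above. Since $\gamma$ has at most countably many jumps, it also follows that they converge to $\gamma(\kappa\log|z|+c)$ a.e.\ on $\{\kappa\log|z|+c>-j\}$. Their complex Hessians are $\geq-O(r^2)$, so on this set the limit agrees a.e.\ with a psh function. A radial psh function is convex in $\log|z|$. As $\gamma$ is monotone and $j$ is arbitrary, $\gamma$ is convex.

By \eqref{eq:two} the convex function $\gamma(s)-s$ is bounded on $\R$, hence constant. So $G(\psi+s)=G\psi+s$, and \eqref{eq:loc} yields $Gu=u+b$ a.e.\ for all $u$, where $b:=G\psi-\psi$. Then $\theta_\psi+m\,dd^cb=\theta_{G^m\psi}\geq0$ for all $m\in\mathbb Z$. Therefore $dd^cb=0$ and $b$ is constant.
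\end{proof}

\subsection{Isometries are affine.}
We denote by $\cE'$ and $\cP'$ the spaces attached to $(Y,\eta,\phi)$.

\begin{thm}\label{thm:aff}
Let $F:\cE\to\cE'$ be an isometry. Then $E\circ F-E$ is constant and $F\psi-\phi$ is bounded. Moreover $F$ extends to a bijection $\cP\to\cP'$ which commutes with the addition of constants, maxima, convex combinations and decreasing limits.
\end{thm}
\begin{proof}
For $t\in\R$, the isometry $w\mapsto F(F^{-1}w+t)$ of $\cE'$ has constant displacement. By Proposition \ref{prop:bdd}, $F(u+t)=Fu+c(t)$, where $c$ is an isometry of $\R$ fixing $0$.

Suppose that $c(t)=-t$. By \eqref{eq:bus}, $E\circ F+E$ is constant, so $F$ reverses the order. Bounded subsets of $\cE'$ have an upper bound in $\cE'$ by Proposition \ref{prop:known}$(iv)$. Hence the unit ball of $\cE$ centered at $\psi$ has a lower bound $w\in\cE$. But for any $x$ and $j$, the functions
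$$
\max\big((1-\eps)\psi+\eps(\rho+\ell_x),\ \psi-j\big)
$$
increase a.e.\ to $\psi$ as $\eps\searrow0$, and they take the value $\psi(x)-j$ at $x$. So $w\equiv-\infty$, which is absurd.

Thus $F(u+t)=Fu+t$. By Lemma \ref{lem:bus}, $E\circ F-E$ is constant and $F$ is an order isomorphism. From $F\psi\leq\phi+C$ and $F^{-1}\phi\leq\psi+C$ we see that $F\psi-\phi$ is bounded.

For $\lambda\in(0,1)$ and $u,v,w\in\cE$, we have $w=(1-\lambda)u+\lambda v$ if and only if
$$
\min\big(u+\lambda a,\,v-(1-\lambda)a\big)\leq w\leq\max\big(u+\lambda a,\,v-(1-\lambda)a\big)\quad\text{for all }a\in\R .
$$
Indeed, at a point $x$ where $u$ and $v$ are finite, the two bounds coincide for $a=v(x)-u(x)$. By Lemma \ref{lem:min} these conditions are preserved by $F$. So $F$ is affine.

An order isomorphism preserves decreasing limits within $\cE$. For $u\in\cP$ put $u^j:=\max(u,\psi-j)$ and $Fu:=\lim_jFu^j$. As $\sup(Fu^j-F\psi)=\sup(u^j-\psi)$, the numbers $\sup_YFu^j$ are bounded, so $Fu\in\cP'$. We have $\max(Fu,F\psi-j)=Fu^j$, which shows that the extension commutes with decreasing limits in $\cP$. The other properties pass to such limits, and the extension of $F^{-1}$ is an inverse.
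\end{proof}

\section{From the affine structure to the manifold: proof of Theorem \ref{thmA}.}\label{sec:A}
Let $F$ be as in Theorem \ref{thm:aff}, and set
$$
T:=\eta+dd^cF\rho,\qquad N:=\{F\rho=-\infty\},\qquad m:=\dim Y.
$$
Fix an isometric embedding $\iota$ of the Riemannian manifold $(X,\omega)$ in a Euclidean space.

\subsection{Construction of the map.}
\begin{lem}\label{lem:f}
There is a plurifine continuous map $f:Y\setminus N\to X$ such that
\begin{equation}\label{eq:f}
F(\rho+\chi)=F\rho+\chi\circ f\quad\text{on }Y\setminus N
\end{equation}
for all $\omega$-psh functions $\chi$. Preimages under $f$ of pluripolar sets are pluripolar, and $Fu-Fv=(u-v)\circ f$ a.e.\ for all $u,v\in\cP$.
\end{lem}
\begin{proof}
A quasi-psh function $\chi$ equals $\eps^{-1}\big((\rho+\eps\chi)-\rho\big)$ for small $\eps$, and $\cP$ is convex. So every element of $\cD(X)$ has the form $c(u-v)$ with $c>0$ and $u,v\in\cP$. As $F$ is affine,
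$$
\Lambda\big(c(u-v)\big):=c(Fu-Fv)
$$
is a well-defined linear map $\cD(X)\to\cD(Y)$. It satisfies $\Lambda1=1$. It also satisfies $\Lambda(h_+)=(\Lambda h)_+$, because $(u-v)_+=\max(u,v)-v$.

Take a countable $\mathbb Q$-vector sublattice of $\cD(X)\cap C^0(X)$ which contains $1$ and is dense in $C^0(X)$. For a.e.\ $y$, the map $h\mapsto\Lambda h(y)$ is a unital lattice homomorphism on it, hence the evaluation at a point $f(y)\in X$. Since $\Lambda$ does not increase $L^\infty$ norms, $\Lambda\chi=\chi\circ f$ a.e.\ for all smooth $\chi$.

For smooth $\chi$ the function $\Lambda\chi=\eps^{-1}(F(\rho+\eps\chi)-F\rho)$ is bounded and plurifine continuous on $Y\setminus N$. We choose the representative of $f$ given by $\iota\circ f=\Lambda\iota$. Sets of full measure are plurifine dense, so this representative takes values in $X$, and \eqref{eq:f} holds on all of $Y\setminus N$ for smooth $\omega$-psh $\chi$. Every $\omega$-psh function is a decreasing limit of smooth ones (\cite{BK07}), which gives \eqref{eq:f} in general. The last two claims follow from \eqref{eq:f} and the linearity of $\Lambda$, since every pluripolar set lies in the polar set of an $\omega$-psh function.
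\end{proof}

For smooth $\chi$ the function $\chi\circ f$ is a bounded element of $\cD(Y)$, and \eqref{eq:f} gives
\begin{equation}\label{eq:T}
-C\|\chi\|_{C^2}T\leq dd^c(\chi\circ f)\leq C\|\chi\|_{C^2}T .
\end{equation}
By Lemma \ref{lem:dsh}, $f\in W^{1,2}(Y,X)$. Applying \eqref{eq:T} to the components $\iota_a$ and to their squares, and using \eqref{eq:prod}, we get
\begin{equation}\label{eq:en}
\sum_ai\,\partial(\iota_a\circ f)\wedge\db(\iota_a\circ f)\leq CT .
\end{equation}

\begin{lem}\label{lem:harm}
If $q\in C^\infty(X,\mathbb C)$ is holomorphic on an open set $U$, then $\partial\db(q\circ f)=0$ on $f^{-1}(U)$. At almost every point, $\partial f=0$ or $\db f=0$. In every holomorphic chart of $Y$, with its Euclidean metric, $f$ is a weakly harmonic map into $(X,\omega)$.
\end{lem}
\begin{proof}
Let $\chi\in C^\infty(X)$ be psh on $U$ and let $M>0$. By Lemma \ref{lem:peak}, $U$ is covered by countably many balls $B$ on each of which $M\chi$ agrees with a bounded $\omega$-psh function $g$. We have $T+dd^c(g\circ f)\geq0$ by \eqref{eq:f}, and $f^{-1}(B)$ is plurifine open. Lemma \ref{lem:dsh} thus gives $T+M\,dd^c(\chi\circ f)\geq0$ on $f^{-1}(U)$. Letting $M\to\infty$, we get $dd^c(\chi\circ f)\geq0$ there. Taking $\chi=\pm\mathrm{Re}\,q$ and $\chi=\pm\mathrm{Im}\,q$ proves the first claim.

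Applying it to $q$ and $q^2$, we deduce from \eqref{eq:prod} that $\partial(q\circ f)\wedge\db(q\circ f)=0$ a.e.\ on $f^{-1}(U)$. Let $U$ be a relatively compact ball in a chart with coordinates $z^a$, and let $q$ run through a countable dense set of linear forms in $z$. At a.e.\ point of $f^{-1}(U)$, every linear form then annihilates $\partial f$ or $\db f$. A vector space is not the union of two proper subspaces, so the second claim follows.

Write $f^a:=z^a\circ f$. By \eqref{eq:prod} and the first two claims,
$$
\partial\db(\chi\circ f)=\sum_{a,b}\chi_{a\bar b}(f)\big(\partial f^a\wedge\db\bar f^b+\partial\bar f^b\wedge\db f^a\big)\quad\text{on }f^{-1}(U)
$$
whenever $\chi$ is a polynomial in $z,\bar z$ on $U$. By \eqref{eq:T} and $C^2$ approximation this holds for all smooth $\chi$. Take the Euclidean trace. Since $df$ is complex linear or antilinear and $\omega$ is K\"ahler, we obtain
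$$
\Delta(\chi\circ f)=\sum_k(\nabla^2\chi)\big(df(e_k),df(e_k)\big),
$$
where $(e_k)$ is a real orthonormal frame. Neither side charges $N$. For $\chi=\iota_a$ this is the weak harmonic map equation.
\end{proof}

\begin{prop}\label{prop:mer}
The map $f$ agrees a.e.\ with a meromorphic map from $Y$ to $X$ or to its conjugate. If $T$ has zero Lelong numbers, this map has no indeterminacy.
\end{prop}
\begin{proof}
We use the theorem of Rivi\`ere and Struwe \cite{RS08}: a weakly harmonic $W^{1,2}$ map from a ball $B\subset\R^{2m}$ to a closed Riemannian manifold is continuous if
$$
\sup_{y,r}\ r^{2-2m}\int_{B\cap B_r(y)}|df|^2
$$
is smaller than a constant depending only on $m$ and on the target. By \eqref{eq:en}, $|df|^2$ is dominated by a multiple of the trace measure of $T$. By Lelong's monotonicity formula there is thus $\eps_0>0$ such that the smallness condition holds near every point where the Lelong number of $T$ is less than $\eps_0$. The remaining points form a proper analytic subset $Z$ (\cite{Siu74}).

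So $f$ is continuous on $Y\setminus Z$. By Lemma \ref{lem:harm} its local components are pluriharmonic there, hence real analytic. As $Y\setminus Z$ is connected, one of $\partial f$, $\db f$ vanishes identically.

Replacing $(X,\theta)$ by $(\bar X,-\theta)$ changes neither $\cE$ nor $d$, so we may assume that $f$ is holomorphic on $Y\setminus Z$. Then \eqref{eq:en} gives $f^*\omega\leq CT_{ac}$, where $T_{ac}$ is the absolutely continuous part of $T$. For a K\"ahler form $\omega_Y$ we have $\int_Y(CT_{ac}+\omega_Y)^m<\infty$ (\cite{Bou02}), so the graph of $f$ has finite volume. By Bishop's theorem \cite{Bis64}, its closure in $Y\times X$ is analytic.
\end{proof}

\subsection{End of the proof.}
\begin{proof}[Proof of Theorem \ref{thmA}]
\textbf{Step 1: $f$ is bimeromorphic.} Let $f':X\dashrightarrow Y$ be the map attached to $F^{-1}$. For $\chi\in C^\infty(Y)$, the element $\Lambda^{-1}\chi$ of $\cD(X)$ equals $\chi\circ f'$ outside a pluripolar set. By Lemma \ref{lem:f}, $\chi=\chi\circ f'\circ f$ a.e. Hence $f'\circ f=\mathrm{id}$, and symmetrically $f\circ f'=\mathrm{id}$. So $m=n$ and, after conjugating $X$ if necessary, $f$ is bimeromorphic. We use it to identify Zariski open subsets of $X$ and $Y$.

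\textbf{Step 2: the currents correspond.} Let $u-\psi$ and $v-\psi$ be bounded. Differentiate $E\circ F=E+\mathrm{const}$ at $t=0$ along $u+t(v-u)$. Since $F$ is affine, Proposition \ref{prop:known}$(ii)$ gives
$$
\int(v-u)MA(Fu)=\int(v-u)MA(u).
$$
Take $v=\max(\rho+\chi,\psi-j)$ with $\chi$ smooth and $\omega$-psh, subtract the case $\chi=0$, and let $j\to\infty$. We obtain $MA(Fu)=MA(u)$. By plurifine locality this extends to all $u\in\cP$.

Let $\beta$ be a positive form with constant coefficients in a chart. By Lemma \ref{lem:peak}, near each point $\beta=dd^cg$ for a global $\omega$-psh function $g$. Taking $u=\rho+g$ we find that
$$
(T+\beta)^n/V_\phi=(\theta_\rho+\beta)^n/V_\psi
$$
in the whole chart. Both sides are polynomials in $\beta$. The terms of degree $n$ give $V_\phi=V_\psi$, and those of degree $n-1$ give $\langle T\rangle=\langle\theta_\rho\rangle$. As $\eta_{Fu}-\theta_u$ does not depend on $u$, we conclude that $\langle\eta_{Fu}\rangle=\langle\theta_u\rangle$ for all $u$.

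\textbf{Step 3: the converse.} Again identify Zariski open subsets through $f$. If $u\in\cE$ and $u-u_0$ is bounded, Lemma \ref{lem:dsh} gives
$$
\eta_{v_0}+dd^c(u-u_0)=\big(\eta_{v_0}-\langle\eta_{v_0}\rangle\big)+\langle\theta_u\rangle\geq0 .
$$
So $v_0+(u-u_0)\circ f$, being bounded above, extends to an $\eta$-psh function on $Y$. By symmetry we get an order isomorphism between the sublattices of potentials differing from $u_0$, resp.\ $v_0$, by a bounded function. It preserves non-pluripolar products, hence differences of energies, hence $d$.

These sublattices are dense. Indeed, for $w\in\cE$ we have $\max(w,u_0-j)\to w$ as $j\to\infty$, and $P(w,u_0+s)\to w$ as $s\to\infty$ by \eqref{eq:bus}. So the map extends to an isometry of the complete spaces. It is given by the same formula because $d$-convergence implies $L^1$-convergence.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB} for $p=1$]
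Here $\psi=\phi=0$ and we can take $\rho=0$. Then $h:=F(0)$ is bounded, so $T$ has zero Lelong numbers. By Proposition \ref{prop:mer}, $f$ and its inverse are defined everywhere. Theorem \ref{thmA} gives $\eta+dd^ch=\pm f^*\omega$, and $h$ is smooth by elliptic regularity.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corC}]
For a modification $\pi:W\to X$, the map $S\mapsto\pi^*S+[K_{W/X}]$ is a bijection between the positive currents in $c_1(K_X)$ and those in $c_1(K_W)$ (see \cite{BEGZ10}). It matches the currents with minimal singularities and their non-pluripolar parts. So $(i)$ follows from the two parts of Theorem \ref{thmA}. In $(ii)$ we have $V_{\psi_1}<V_{\psi_2}$ by \cite[Theorem 1.3]{DDL18}.
\end{proof}

\begin{rem}\label{rem:norm}
\emph{If a bijection $F$ multiplies distances by $\lambda>0$, then $F/\lambda$ is an isometry onto $\cE^1(Y,\eta/\lambda,\phi/\lambda)$. So Theorem \ref{thmA} applies and gives $V_\phi=\lambda^nV_\psi$. The distance used in \cite{Tru22} is $V_\psi d$. An isometry for that normalization has $\lambda=V_\psi/V_\phi$, which forces $\lambda=1$. The two normalizations therefore have the same isometries.}
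\end{rem}

\section{The distances $d_p$: proof of Theorem \ref{thmB}.}\label{sec:B}
In this section $\theta=\omega$ is K\"ahler, $\psi=0$ and $\cE^p:=\cE^p(X,\omega)$. A \emph{geodesic} is a psh geodesic, that is, the upper envelope of the subgeodesics below given endpoints. We use the following known facts.
\begin{itemize}
\item Geodesics are monotone in their endpoints, have constant $d_p$-speed, and $E$ is affine along them. For $p>1$ they are the only metric geodesics (\cite{Dar15}, \cite{DL20}).
\item Geodesics with endpoints in $\cH$ have bounded Laplacian, hence are $C^1$ (\cite{Che00}). For endpoints with bounded Laplacian, $d_p(u_0,u_1)^p=\int_X|\dot u_t|^pMA(u_t)$ for all $t$, and so $d_p(u_0,u_1)\leq\sup|u_0-u_1|$ (\cite{Dar15}).
\item The function $t\mapsto d_p(u_t,v_t)$ is convex for any two geodesics (\cite{BDL17}, \cite{CC21}).
\item $\cE^2$ is a CAT(0) space, and $P(\cdot,w)$ is $1$-Lipschitz for $d_2$ (\cite{Dar17}).
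\item Smooth geodesics solve $\ddot\varphi=Q_\varphi(\dot\varphi,\dot\varphi)$, where $Q_\varphi(a,b)$ is a fixed positive multiple of $\langle\nabla a,\nabla b\rangle_{\omega_\varphi}$. The curvature $R(a,b)c$ of the connection $\dot\xi-Q_\varphi(\dot\varphi,\xi)$ is a fixed non-zero multiple of the Poisson bracket $\{\{a,b\},c\}$ of $\omega_\varphi$ (\cite{Mab87}, \cite{Don99}).
\end{itemize}
When a base point $u$ is fixed, $(v_t)_{t\in[0,1]}$ denotes the geodesic from $u$ to $v$.

\subsection{Tangent vectors and their laws.}
\begin{lem}\label{lem:app}
Let $(\varphi_t)_{t\in[0,1]}$ be a smooth path in $\cH$ with $|\ddot\varphi-Q_\varphi(\dot\varphi,\dot\varphi)|\leq\delta$. Then the geodesic with the same endpoints differs from $\varphi_t$ by at most $\delta t(1-t)/2$.
\end{lem}
\begin{proof}
The path $\varphi_t-\delta t(1-t)/2$ is a subgeodesic. For $\delta'>\delta$, view $\Phi:=\varphi_t+\delta't(1-t)/2$ as a function on the product of $X$ with a strip. The form $\omega+dd^c\Phi$ is nowhere semipositive, so the geodesic minus $\Phi$ has no interior maximum.
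\end{proof}

\begin{lem}\label{lem:log}
For $u\in\cH$, the map $\cH\ni v\mapsto\dot v_0$ extends to a $1$-Lipschitz map $\log_u:\cE^p\to L^p(MA(u))$, and
\begin{equation}\label{eq:log}
\|\log_uv-\log_uz\|_p=\lim_{t\to0}d_p(v_t,z_t)/t .
\end{equation}
Moreover $\log_uv_t=t\log_uv$, $\log_u(v+c)=\log_uv+c$, and $\log_u(u+\eps a)=\eps a+O(\eps^2)$ for smooth $a$.
\end{lem}
\begin{proof}
Lemma \ref{lem:app}, applied to straight segments, gives the last formula. It also gives $d_p(u+ta,u+tb)=t\|a-b\|_p+o(t)$ for smooth $a,b$. For $v\in\cH$ we have $v_t=u+t\dot v_0+o(t)$ uniformly, with $\dot v_0$ continuous. Uniform approximation then yields \eqref{eq:log} on $\cH$, as well as
$$
d_p(v_t,u+ta)/t\to\|\log_uv-a\|_p\qquad(a\in C^\infty(X)).
$$
By convexity $d_p(v_t,z_t)\leq t\,d_p(v,z)$. So $\log_u$ is $1$-Lipschitz, and both limit formulas extend to $\cE^p$ by density. The second one implies $\log_uv_t=t\log_uv$. The formula for $v+c$ is clear on $\cH$.
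\end{proof}

For $u,v\in\cH$ let $\nu_{u,v}$ be the law of $\log_uv$ under $MA(u)$. Then
\begin{equation}\label{eq:nu}
d_q(u+\tau,v)^q=\int_\R|s-\tau|^q\,d\nu_{u,v}(s)\qquad(\tau\in\R,\ 1\leq q\leq p).
\end{equation}
The case $q=1$ determines $\nu_{u,v}$, and shows that $\nu_{v,u}$ is its image under $s\mapsto-s$. By Lemma \ref{lem:log}, $\nu_{u,v}$ is therefore $1$-Lipschitz in each variable, from $d_p$ to the Wasserstein distance $W_p$. So it extends to $\cE^p\times\cE^p$, and \eqref{eq:nu} remains true. Its mean is $E(v)-E(u)$ by \eqref{eq:bus}. Since $v_t-t\tau$ is a geodesic, $\nu_{u,v_t}$ is the dilation of $\nu_{u,v}$ by $t$.

\subsection{Flat triangles.}
\begin{defn}
Let $u,v,z\in\cE^2$. We say that $v$ and $z$ \emph{commute at} $u$ if $d_2(v_t,z_t)=t\,d_2(v,z)$ for all $t\in[0,1]$.
\end{defn}
This relation is preserved by isometries of $\cE^2$. The potential $u+c$ commutes at $u$ with every $v$, because $v_t-tc$ is a geodesic.

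\begin{prop}\label{prop:com}
Let $u,v,z\in\cE^2$. Then $v$ and $z$ commute at $u$ if and only if $t\mapsto P(v_t,z_t+t\sigma)$ is a geodesic for every $\sigma\in\R$. In particular $P(v_t,u)$ is always a geodesic. If $v$ commutes with $z$ at $u$, then so does $P(v,u)$.
\end{prop}
\begin{proof}
Let $y_t$ be the geodesic from $u$ to $P(v,z+\sigma)$, so that $y_t\leq P(v_t,z_t+t\sigma)$. Let $\nu:=\nu_{z,v}$, and let $\nu^t$ be the dilation of $\nu_{z_t,v_t}$ by $1/t$. As $E$ is affine along geodesics, $\nu$ and $\nu^t$ have the same mean, and
$$
\int|s-\sigma|\,d(\nu-\nu^t)=d_1(v,z+\sigma)-\frac1td_1(v_t,z_t+t\sigma)=\frac2t\Big(E\big(P(v_t,z_t+t\sigma)\big)-E(y_t)\Big).
$$
This continuous function of $\sigma$ is non-negative, and it vanishes exactly when $P(v_t,z_t+t\sigma)=y_t$. Its integral over $\sigma\in\R$ equals
$$
\int s^2\,d(\nu-\nu^t)=d_2(v,z)^2-t^{-2}d_2(v_t,z_t)^2.
$$
This proves the equivalence, and the choice $z=u$ gives the second claim. For the last one, write
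$$
P\big(P(v_t,u),z_t+t\sigma\big)=P\big(P(v_t,z_t+t\sigma),u\big).
$$
The right-hand side is a geodesic by the first two claims.
\end{proof}

At a smooth base point, commutation can be localized on $X$.

\begin{prop}\label{prop:loc}
Let $u\in\cH$ and let $\Omega$ be a connected open subset of $X$.
\begin{itemize}
\item[i)] Let $b\in C^\infty(X)$ be constant near $\overline\Omega$. For $\eps>0$ small, $u+\eps b$ commutes at $u$ with $u+a$ for all $C^2$-small $a\in C_c^\infty(\Omega)$.
\item[ii)] If $w\in\cE^2$ commutes at $u$ with $u+a$ for all $C^2$-small $a\in C_c^\infty(\Omega)$, then $\log_uw$ is constant on $\Omega$.
\end{itemize}
\end{prop}
\begin{proof}
$(i)$ Put $v:=u+\eps b$ and $z:=u+a$. Choose open sets $\Omega\Subset\Omega_1\Subset\Omega_2$ such that $\eps b$ equals a constant $c$ on $\Omega_2$. Let $\chi\geq0$ be smooth, zero on $\Omega_1$ and equal to $1$ outside $\Omega_2$. For $\eps$ small, $u+tc-\chi\sup|\eps b-c|$ is a subgeodesic below the endpoints $u$ and $v$. Also $v_t\leq u+t\eps b$ by convexity in $t$. Hence $v_t=u+tc$ on $\Omega_1$. In the same way $z_t=u$ near $X\setminus\Omega_1$ when $a$ is small.

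It follows that $s\mapsto v_{(1-s)t}+z_{st}-u$ locally solves the homogeneous Monge-Amp\`ere equation, so it is the geodesic from $v_t$ to $z_t$. Computing its speed at $s=0$,
$$
t^{-2}d_2(v_t,z_t)^2=\int_X(\dot z_0-\dot v_t)^2MA(v_t)=d_2(u,v)^2+\int_X(\dot z_0^2-2c\dot z_0)MA(u).
$$
The right-hand side does not depend on $t$.

$(ii)$ Write $Q:=Q_u$, and let $Q'(c;a,b)$ be the derivative of $Q_\varphi(a,b)$ at $\varphi=u$ in the direction $c$. The third order expansion of the exponential map is
$$
\mathrm{Exp}(a):=u+a+\tfrac12Q(a,a)+\tfrac16\big(Q'(a;a,a)+2Q(Q(a,a),a)\big).
$$
Fix $a,b\in C_c^\infty(\Omega)$ and put $\varphi_t:=\mathrm{Exp}(\eps(a+tb))$, $t\in[-1,1]$. Expanding in $\eps$,
$$
\ddot\varphi-Q_\varphi(\dot\varphi,\dot\varphi)=\tfrac23\eps^3r+O(\eps^4),
$$
where
$$
r:=Q'(b;a,b)-Q'(a;b,b)+Q(a,Q(b,b))-Q(b,Q(a,b))=R(a,b)b .
$$
The case $a=0$ and Lemma \ref{lem:app} give $\log_u\mathrm{Exp}(\eps b)=\eps b+O(\eps^4)$, uniformly for $b$ bounded in $C^\infty$. In general $\varphi_t+\frac13(1-t^2)\eps^3r$ solves the geodesic equation up to $O(\eps^4)$. So the midpoint $y$ of $\varphi_{-1}$ and $\varphi_1$ equals $\mathrm{Exp}(\eps a+\frac13\eps^3r)+O(\eps^4)$, and
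$$
\log_uy=\eps a+\tfrac13\eps^3r+O(\eps^4),\qquad\log_u\varphi_{\pm1}=\eps(a\pm b)+O(\eps^4).
$$

Put $\zeta:=\log_uw$. Since $\varphi_{\pm1}-u\in C_c^\infty(\Omega)$, the assumption and \eqref{eq:log} give $d_2(w,\varphi_{\pm1})=\|\zeta-\log_u\varphi_{\pm1}\|_2$. Insert this in the CAT(0) inequality
$$
d_2(w,y)^2\leq\tfrac12d_2(w,\varphi_1)^2+\tfrac12d_2(w,\varphi_{-1})^2-\tfrac14d_2(\varphi_1,\varphi_{-1})^2 .
$$
As $\log_u$ is $1$-Lipschitz, the parallelogram law yields
$$
\|\zeta-\log_uy\|_2^2\leq\big\|\zeta-\tfrac12(\log_u\varphi_1+\log_u\varphi_{-1})\big\|_2^2 .
$$
Hence $\eps^3\int\zeta r\,MA(u)\geq-O(\eps^4)$. Replacing $a$ by $-a$, we get $\int_X\zeta\,\{\{a,b\},b\}\,\omega_u^n=0$.

In a Darboux chart inside $\Omega$, take $b$ linear near the support of $a$. We find that $\partial_e^2\zeta=0$, as a distribution, for every constant vector $e$. So $\zeta$ is affine in every Darboux chart. If it were not constant, we could take $\zeta$ as the first coordinate $q_1$ of such a chart, and the symplectic change $q_1\mapsto q_1+p_1^2$ would give a contradiction.
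\end{proof}

\subsection{The case $p=2$.}
The flip $I$ is an involution which shifts $\nu_{u,v}$ by $-2$ times its mean. It is therefore an isometry of $\cE^2$, and $I(u+c)=I(u)-c$.

\begin{proof}[Proof of Theorem \ref{thmB} for $p=2$]
\textbf{Step 1: constants.} Let $u\in\cH$. The potential $w:=F^{-1}(Fu+c)$ commutes at $u$ with every element. By Proposition \ref{prop:loc}$(ii)$, $\log_uw$ is a constant $c'$, and $w=u+c'$ by \eqref{eq:nu}. Hence $F(u+c)=Fu\pm c$. The sign does not depend on $u$, by continuity. Composing with $I$ if necessary, we assume that $F(u+c)=Fu+c$ on $\cE^2$.

\textbf{Step 2: a second lattice structure on $L^2$.} Fix $u\in\cH$, and put $\mu:=MA(u)$ and $u':=Fu$. No regularity is known for $u'$. For $v\in\cE^2(Y,\eta)$ set $Lv:=\log_uF^{-1}v\in L^2(\mu)$, and let $v_t$ be the geodesic from $u'$ to $v$. Then
$$
Lv_t=tLv,\qquad L(v+c)=Lv+c,\qquad\|Lv-Lz\|_2=\lim_{t\to0}d_2(v_t,z_t)/t,
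$$
and the positive multiples of the $Lv$ are dense in $L^2(\mu)$. Define
$$
\nu'(Lv):=\nu_{u',v},\qquad S(Lv):=LP(v,u'),\qquad D(Lv,Lz):=\lim_{t\to0}d_1(v_t,z_t)/t .
$$
These three objects are homogeneous under $v\mapsto v_t$, $z\mapsto z_t$; for $S$ this is Proposition \ref{prop:com}. They are $1$-Lipschitz in each variable for $d_2$, and so, by homogeneity, for the norm of $L^2(\mu)$. Hence they are well defined and extend to $L^2(\mu)$ by positive homogeneity and continuity. By \eqref{eq:nu}, $\int(s-\tau)^2d\nu'(\xi)=\|\xi-\tau\|_2^2$. In particular $\nu'(\xi)$ has mean $\int\xi\,d\mu$.

The function $D$ is jointly convex. Indeed, let $y^t$ be the midpoint of $v_t$ and $\tilde v_t$. Since $L$ is $1$-Lipschitz, the parallelogram law gives $Ly^t/t\to(Lv+L\tilde v)/2$. Convexity of $D$ then follows from that of $d_1$ and from $D(Lv,Lz)\leq d_1(v,z)$. Being also homogeneous, symmetric and zero on the diagonal, $D$ has the form $D(\xi,\zeta)=\mathsf n(\xi-\zeta)$ for a seminorm $\mathsf n$. We have
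\begin{equation}\label{eq:n}
\mathsf n(\xi-\tau)=\int|s-\tau|\,d\nu'(\xi),
\end{equation}
so $\mathsf n$ is a norm. Put $\mathsf n_+(\xi):=\frac12\big(\mathsf n(\xi)+\int\xi\,d\mu\big)\geq0$, and define a vector space order by $\xi\preceq\zeta\iff\mathsf n_+(\xi-\zeta)=0$. Note that
$$
\mathsf n_+(Lv-Lz)=\lim_{t\to0}d_1\big(v_t,P(v_t,z_t)\big)/t .
$$
This formula and Proposition \ref{prop:known}$(iii)$ give
$$
S\xi\preceq\xi,\qquad S\xi\preceq0,\qquad\mathsf n(\xi-S\xi)=\mathsf n_+(\xi),\qquad\mathsf n_+(S\zeta-S\xi)\leq\mathsf n_+(\zeta-\xi).
$$
If $\zeta\preceq\xi$ and $\zeta\preceq0$, it follows that $\zeta=S\zeta\preceq S\xi$. So $S\xi$ is the infimum of $\xi$ and $0$, and $\preceq$ is a lattice order.

The norm $\mathsf n$ is additive on the positive cone, and $\mathsf n(\xi)=\mathsf n_+(\xi)+\mathsf n_+(-\xi)$ is the norm of the modulus of $\xi$. By \eqref{eq:n}, the infimum of $\xi$ and the constant $\tau$ converges to $\xi$ as $\tau\to+\infty$, so $1$ is a weak unit of the completion. By Kakutani's representation theorem \cite{Kak41}, the completion is the $L^1$ space of a probability measure $\mu'$, with $1$ corresponding to the constant function. We thus obtain a linear map $U:L^2(\mu)\to L^1(\mu')$ with
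$$
U1=1,\qquad US\xi=\min(U\xi,0),\qquad\text{law of }U\xi=\nu'(\xi),
$$
the last equality by \eqref{eq:n}. In particular $U$ preserves $L^2$ inner products.

\textbf{Step 3: $U\mathbf 1_A$ takes at most two values.} Let $A$ be the interior of a smoothly embedded closed ball. Choose connected open sets $\Omega_1\Subset A$ and $\Omega_0\Subset X\setminus\overline A$, and a smooth function $0\leq b\leq1$ equal to $i$ near $\overline{\Omega_i}$. For $\tau\in\R$ and small $\eps$ put $v:=u+\eps(b-\tau)$.

By Proposition \ref{prop:loc}$(i)$, $v$ commutes at $u$ with all small perturbations of $u$ supported in $\Omega_i$. By Proposition \ref{prop:com}, applied on $Y$, the same is true of $F^{-1}P(Fv,u')$. So $S(\log_uv)$ is constant on each $\Omega_i$, by Proposition \ref{prop:loc}$(ii)$. Divide by $\eps$, let $\eps\to0$, and then let the $\Omega_i$ exhaust the two sides of $\partial A$. We get $S(\mathbf 1_A-\tau)\in\mathrm{span}(1,\mathbf 1_A)$, that is,
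$$
\min(U\mathbf 1_A,\tau)\in\mathrm{span}(1,U\mathbf 1_A)\qquad\text{for all }\tau\in\R .
$$
Hence $U\mathbf 1_A$ takes at most two values. This property is closed in $L^2$. Moreover any measurable set is approximated in measure by embedded balls: approximate it by finitely many disjoint balls and join these by thin tubes. So the conclusion holds for all measurable $A$.

\textbf{Step 4: the form of $U$.} Let $A_1,A_2,A_3$ be a partition of $X$ with masses $a_i>0$. The functions $U\mathbf 1_{A_i}$ are two-valued and linearly independent, and their sum is $1$. The first two generate a partition with at least three atoms. It cannot have four, since their sum would then take at least three values. So there is a partition $B_1,B_2,B_3$, with masses $b_i>0$, such that
$$
U(\mathbf 1_{A_i}-a_i)=\beta_i(\mathbf 1_{B_i}-b_i)
$$
for $i=1,2$. As the sum is two-valued, $\beta_1=\beta_2=:\beta$, and the formula also holds for $i=3$ with the same $\beta$. Inner products give $a_ia_j=\beta^2b_ib_j$ for $i\neq j$. Thus $a_i=|\beta|b_i$ and $\beta=\pm1$.

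For a set $A_1$ of mass less than $1/2$, the sign $\beta$ is determined by the law of $U\mathbf 1_{A_1}$, and it is the same for two disjoint such sets. Two sets of mass less than $1/4$ are both disjoint from a third one, so they all have the same sign. If $\beta=1$, then $U$ maps indicators of small sets to indicators of the same mass, and it preserves disjointness by orthogonality. So $U$ preserves the laws of simple functions, and then of all functions. If $\beta=-1$, the same holds for $\xi\mapsto2\int\xi\,d\mu-U\xi$.

\textbf{Step 5: conclusion.} We have shown that each $u\in\cH$ satisfies one of two alternatives: $\nu_{Fu,Fv}=\nu_{u,v}$ for all $v$, or $\nu_{Fu,Fv}$ is the reflection of $\nu_{u,v}$ about its mean for all $v$. Both are closed conditions on $u$. They exclude each other, as one sees by taking $v=u+\eps a$ with $a$ of asymmetric law. Since $\cH$ is connected and dense, one of them holds on all of $\cE^2$.

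In the first case $F$ preserves $d_1$. In the second, $F\circ I$ changes $\nu_{u,v}$ by $s\mapsto-s$, so it preserves $d_1$. The map in question extends to an isometry of the spaces $\cE^1$, and the case $p=1$ applies.
\end{proof}

\subsection{The remaining exponents.}
\begin{proof}[Proof of Theorem \ref{thmB} for $p\neq1,2$]
Assume first that $F(u+c)=Fu\pm c$ with a fixed sign. By \eqref{eq:nu},
$$
\int|s-\tau|^p\,d\nu_{u,v}=\int|{\pm s}-\tau|^p\,d\nu_{Fu,Fv}\qquad(\tau\in\R).
$$
If $p$ is not an even integer, these integrals determine the measure, by the Plotkin-Rudin equimeasurability theorem in its real form (\cite{Har81}). So $F$ preserves $d_1$, and it has the form \eqref{eq:geom}.

If $p\geq4$ is even, the integrals determine the moments of order at most $p$. So $F$ preserves $d_2$, and $F$ or $F\circ I$ has the form \eqref{eq:geom}. In the latter case $I$ would preserve $d_p$, which gives $\|a-2\int a\,MA(0)\|_p=\|a\|_p$ for all $a\in L^p(MA(0))$. For the indicator of a set of small mass $\alpha$, the $p$-th powers of the two sides are $\alpha-2p\alpha^2+O(\alpha^3)$ and $\alpha$. So this case does not occur.

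Now let $F$ be arbitrary and put $Gw:=F(F^{-1}w+c)$, an isometry with constant displacement. Since $p>1$, the line $s\mapsto G(w+s)$ is a geodesic. The function $s\mapsto d_p(G(w+s),Gw+s)$ is then convex, bounded on $\R$ and zero at $0$, so it vanishes. By the first part $G$ has the form \eqref{eq:geom}, and it extends to an isometry of $\cE^1(Y,\eta)$. Its displacement is bounded because $d_1\leq d_p$, so it is a translation by Proposition \ref{prop:bdd}. Hence $F(u+c)=Fu\pm c$, and the first part applies to $F$.
\end{proof}

\end{document}
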